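\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,amsthm,bbm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\ind}{\mathbbm 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\bW}{\overline W}
\newcommand{\N}{\mathsf N}
\newcommand{\m}{\mathfrak m}

\title{Universal fluctuations of directed polymers in a random environment at the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the scaling limit of the fluctuations of the directed polymer on $\Z^d$, $d\ge 3$, at the critical inverse temperature $\beta_c$. Centered diffusive averages of the partition function, and of its logarithm, are of exact order $(\log n)^{-2d/(d+2)}$. Once normalized, they converge to the solution of the heat equation driven by a one-sided $(1+\frac2d)$-stable white noise. The intensity of this noise is an explicit function of $d$, so the limit does not depend at all on the law of the environment. We also prove that the moment of order $1+\frac2d$ of the partition function grows like $\log n$. The proof shows that the law of the coarse-grained environment evolves with the scale according to the Derrida--Retaux equation, and converges to its critical self-similar solution.
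\end{abstract}

\maketitle

\section{Introduction and main result}

Consider i.i.d.\ variables $(\omega_{t,x})_{t\in\Z,x\in\Z^d}$ with exponential moments of all orders, and set $\zeta_{t,x}:=e^{\beta\omega_{t,x}}/\E[e^{\beta\omega_{t,x}}]$. Writing $E_x$ for the expectation of a simple random walk $X$ started at $x$, define for $s\le t$
\[
Z_{s,t}(x,y):=E_x\Big[\prod_{i=1}^{t-s}\zeta_{s+i,X_i}\,\ind_{\{X_{t-s}=y\}}\Big],\qquad
V_{s,t}(x):=\sum_y Z_{s,t}(x,y),\qquad W_n:=V_{0,n}(0).
\]
The martingale $W_n$ is the normalized partition function of the directed polymer. When $d\ge3$ there is a threshold $\beta_c>0$ such that its limit $W_\infty$ is positive for $\beta<\beta_c$ and vanishes for $\beta>\beta_c$ \cite{B89,CY06,IS88}. Junk and Lacoin \cite{JL_ASENS,JL_tail,JL_ORB} proved that $W_\infty$ is still positive at $\beta_c$, and that its tail exponent there is $1+\frac2d$. In the whole paper,
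\[
d\ge3,\qquad \beta=\beta_c<\infty,\qquad p:=1+\frac2d .
\]

The field $(t,x)\mapsto V_{-t,0}(x)$ solves the lattice stochastic heat equation with multiplicative noise and flat initial condition. Its logarithm is a lattice version of the KPZ interface, and $\beta_c$ marks the roughening transition. For $t>0$ and $f\in C_c(\R^d)$ we set $f_n(x):=n^{-d/2}f(x/\sqrt n)$ and
\begin{align*}
\cX_n(t,f)&:=\sum_x f_n(x)\big(V_{-\lfloor tn\rfloor,0}(x)-1\big),\\
\cH_n(t,f)&:=\sum_x f_n(x)\big(\log V_{-\lfloor tn\rfloor,0}(x)-\E\log W_{\lfloor tn\rfloor}\big).
\end{align*}
At high temperature these fields are of order $n^{-(d-2)/4}$ and asymptotically Gaussian. We determine their size and their law at the transition.

\subsection{The main result}

Let $\varrho_t$ be the centered Gaussian density with covariance $\frac td I_d$. Let $\mathcal L$ be the centered L\'evy white noise on $\R_+\times\R^d$ with L\'evy measure
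\[
c_d\, z^{-1-p}\,\ind_{\{z>0\}}\dd z,\qquad\text{where}\quad c_d:=\frac{8\pi}{2^{2/d}d^2}\Big(1+\frac2d\Big)^{d/2}.
\]
Thus $\E\exp(-\int h\,\dd\mathcal L)=\exp(c_d\Gamma(-p)\int h^p)$ for $h\ge0$. The solution of $\partial_t\mathcal U=\frac1{2d}\Delta\mathcal U+\mathcal L$ started from $0$ is
\[
\mathcal U(t,f):=\int_0^t\int_{\R^d}(\varrho_{t-s}*f)(y)\,\mathcal L(\dd s,\dd y).
\]

\begin{theorem}\label{main}
At $\beta=\beta_c$ we have, in the sense of finite dimensional distributions in $(t,f)$,
\[
(\log n)^{\frac{2d}{d+2}}\,(\cX_n,\cH_n)\ \Longrightarrow\ (\mathcal U,\mathcal U).
\]
\end{theorem}

There is no model-dependent constant in this statement, although $\beta_c$ is not explicit. In dimension $3$, for instance, every environment gives the same $\frac53$-stable field at the scale $(\log n)^{-6/5}$. The proof also gives the growth of the critical moment.

\begin{theorem}\label{moment}
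At $\beta=\beta_c$ there exist $c,C>0$ such that $c\log n\le\E[W_n^{1+2/d}]\le C\log n$ for all $n\ge2$.
\end{theorem}

\subsection{Comparison with the existing literature}

Gaussian limits for $\cX_n$ and $\cH_n$, or for their continuum analogues, were obtained at small $\beta$ in \cite{GRZ18,MU18}. They were extended in \cite{CNN22,LZ22} to the whole region $\beta<\beta_2$ where $W_n$ is bounded in $L^2$. In that region the amplitude of the limit depends on $\beta$ and on the environment.

Beyond $\beta_2$, Junk \cite{J22} showed that $|\cX_n|=n^{-\xi+o(1)}$, with $\xi$ an explicit function of the tail exponent of $W_\infty$ (see \cite{JL_tail} for unbounded environments). He suggested that the limit should be stable, and that the model should resemble a heavy-tailed polymer after coarse graining. At $\beta_c$ one has $\xi=0$. These results then only say that $\cX_n$ tends to zero more slowly than any power of $n$. We are not aware of a prediction for the normalization or for the constant in Theorem~\ref{main}.

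Junk and Lacoin \cite{JL_tail} asked what distinguishes $\beta_c$ from the rest of the weak disorder phase, and Theorem~\ref{main} addresses this question. They also proved that $\E[W_n^p]\le Cn$, and conjectured a growth exponent which vanishes at $\beta_c$. Theorem~\ref{moment} proves this case of their conjecture and gives the exact order. Their local limit theorem at $\beta_c$ \cite{JL_LLT} is one of our inputs.

\subsection{Discussing the origin of the logarithm}

This subsection is heuristic and is not used in the proofs. Suppose that, at time scale $e^s$, the disorder acts like a Poisson cloud of point weights $z$ with intensity $\nu(\dd z)$. Let $q_t(x):=P(X_t=x)$. Seen from afar, two weights $z,z'$ separated by $(t,x)$ form a single weight $zz'q_t(x)$. The exponent $p$ is the one for which
\begin{equation}\label{kappa}
\sum_x q_t(x)^p\sim\frac\kappa t,\qquad \kappa:=\frac12\int(2\varrho_1)^p=\frac{2^{2/d}d}{2\pi p^{d/2}},
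\end{equation}
so all values of $\log t$ contribute equally to the measure $z^p\nu(\dd z)$. Weights smaller than $e^{ds/2}$ are averaged out. The density $g_s$ of $\kappa z^p\nu(\dd z)$ in the variable $x=\frac2d\log z-s$ should therefore satisfy
\begin{equation}\label{DR}
\partial_s g_s(x)=\partial_x g_s(x)+\int_0^x g_s(y)g_s(x-y)\dd y,\qquad x>0 .
\end{equation}
Evaluating the solution $2s^{-2}e^{-2x/s}$ at $x=0$ and $s=\log n$ gives $\nu(\dd z)\approx c_d(\log n)^{-2}z^{-1-p}\dd z$, with $c_d=4/(d\kappa)$.

Up to a factor $2$ in the normalization, \eqref{DR} is the equation introduced by Derrida and Retaux \cite{DR14} for a toy model of depinning, and the above solution is theirs. The criticality condition $\int xg_s=\frac12$, the role of the third moment, and the linearization of the Riccati equation solved by the Laplace transform come from the literature on that model \cite{CDDHLS,CDDS,CEGM,DR14}.

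\subsection{Notation and paper organization}

We write $\|\cdot\|_r$ for the norm of $L^r(\bbP)$, $|\cdot|_r$ for that of $\ell^r(\Z^d)$, and $|x|$ for the sup norm of $x\in\Z^d$. The transition matrix of the walk over $t$ steps is $P_t$, and $\cF_t$ is generated by the environment up to time $t$. For $f\in\ell^1$ we set
\[
W_n(f):=\langle f,V_{0,n}\rangle,\qquad \bW_n(f):=\langle f,V_{0,n}-1\rangle,\qquad M_r(n):=\E[W_n^r],\qquad M(n):=M_p(n).
\]
The endpoint distribution is $\mu_n:=Z_{0,n}(0,\cdot)/W_n$. By Jensen's inequality $\E[W_n(\mu)^r]\le M_r(n)$ for every probability $\mu$, and hence $M(2n)\le M(n)^2$. We also set $U_{s,t}(y):=\sum_xZ_{s,t}(x,y)$. By time reversal, the field $U_{0,n}$ is $\zeta_{n,\cdot}$ times an independent copy of $V_{0,n-1}$.

The following statement lists all the results on polymers that we use.

\begin{thmA}
\begin{itemize}
\item[(i)] \cite{JL_tail,JL_ORB} For $u\ge1$, $cu^{-p}\le\bbP(W_\infty\ge u)\le\bbP(\sup_nW_n\ge u)\le Cu^{-p}$.
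\item[(ii)] \cite{BT10,BS10,JL_ASENS} We have $\beta_c>\beta_2$, so that $\E[W_n^2]$ grows exponentially.
\item[(iii)] \cite{JL_LLT} For $1\le r<p$ we have $\|Z_{0,n}(0,x)\|_r\le C_rn^{-d/2}e^{-|x|^2/(C_rn)}$ and, with $\ell=\lfloor n/2\rfloor$,
\[
\lim_{n\to\infty}n^{d/2}\sup_x\|Z_{0,n}(0,x)-W_\ell\, U_{\ell,n}(x)\,q_n(x)\|_r=0 .
\]
\end{itemize}
\end{thmA}

By (i), $M_r(\infty)<\infty$ for $r<p$, $M(n)\uparrow\infty$, and
\begin{equation}\label{trunc}
\E[W_n^p;W_n\le z]\le C\log z\qquad\text{for } z\ge2.
\end{equation}
Since $\E[W_n^2]\le e^{Cn}$, this implies $M(n)\le Cn$.

We make constant use of the weak moment $\N(Y):=\sup_{u>0}u^p\,\bbP(|Y|>u)$. The quantity $\N(\cdot)^{1/p}$ is equivalent to a norm and controls $\|\cdot\|_r$ for $r<p$. Moreover $\N(Y)$ is at most the mean of its conditional version, and
\begin{equation}\label{weakfacts}
\E[|Y|\wedge Y^2]\le C\N(Y),\qquad \E[|Y|^p;a<|Y|\le b]\le C\N(Y)\log(2b/a).
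\end{equation}
For martingale differences $Y_i$ and $r\in[1,2]$,
\begin{equation}\label{vbe}
\E\Big|\sum Y_i\Big|^r\le2\sum\E|Y_i|^r,\qquad \N\Big(\sum Y_i\Big)\le C\sum\N(Y_i).
\end{equation}
The first is the von Bahr--Esseen inequality \cite{vBE}. The second follows by splitting each $Y_i$ at level $u$ and estimating the two recentered sums in $L^2$ and in $L^1$.

Finally, we always write
\[
k:=\log n,\qquad L=L_n:=\exp\big((\log k)^2\big).
\]
The constants $c,C>0$ may change from line to line, and $n$ is assumed large.

Section~\ref{outline} states four propositions and deduces the convergence of $\cX_n$. They are proved in Sections~\ref{secA}--\ref{secD}, and Theorem~\ref{moment} is obtained in Section~\ref{secD}. Section~\ref{secE} treats $\cH_n$.

\section{The outline of the proof of Theorem \ref{main}}\label{outline}

\subsection{The main steps}

The first step shows that the critical polymer is weakly coupled at large scales. This provides the small parameter for the rest of the proof. Let $\Phi(w):=\sqrt{1+w^2}-1$. This function is convex, $1$-Lipschitz and comparable to $|w|\wedge w^2$. For a probability $\mu$ we set $D_n(\mu):=\E\,\Phi(\bW_n(\mu))$. We let $\pi_j$ be the uniform probability on a cube of side $\lceil2^{j/2}\rceil$, and $\eta_j:=\N(\bW_{2^j}(\pi_j))$.

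\begin{proposition}\label{apriori}
\begin{itemize}
\item[(i)] For every $f\in\ell^1$,
\[
\E|\bW_n(f)|^p\le\frac{Cn|f|_p^p}{M(n)}\qquad\text{and}\qquad \N(\bW_n(f))\le\frac{Cn|f|_p^p}{M(n)^2}.
\]
\item[(ii)] $M(n)=k^{1+o(1)}$.
\item[(iii)] If $0\le\log(n/m)\le(\log k)^5$, then $D_n(q_m)\le k^{-2+o(1)}$ and $\E|\bW_n(q_m)|^p\le k^{-1+o(1)}$.
\item[(iv)] There is no $c>0$ such that $\eta_j=O(j^{-2-c})$.
\end{itemize}
\end{proposition}

Next we define the coarse-grained environment. Let $\tau$ be a power of $2$, and let $R_\tau$ be the smallest power of $2$ above $\sqrt\tau L_\tau$. Let $B_\tau$ be the set of even sites of $[0,R_\tau)^d$. We set $\xi_\tau:=S_\tau-\E S_\tau$, where $S_\tau$ is the contribution to $W_\tau(\ind_{B_\tau})$ of the paths that stay in this cube.

Tile $\Z^d$ by translates of the cube, and the time axis by intervals of length $\tau$. A \emph{cell} $b$ consists of one of the intervals, $(t_b,t_b+\tau]$, and of the even or the odd sites of one of the cubes. We let $x_b$ be one of these sites, and define $\xi_b$ in the same way as $\xi_\tau$. The $\xi_b$ are i.i.d., since a reflection of the cube exchanges the two parities.

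\begin{proposition}\label{linear}
Assume that $\tau L^4\le m\le n/2$, that $\log(n/\tau)\le2(\log k)^4$, and that $m$ and $n$ are endpoints of intervals of the tiling. Then
\[
P_mV_{m,n}(x)-1=\sum_{b:\ m\le t_b<n}q_{t_b}(x_b-x)\,\xi_b+\mathcal R(x),
\]
where $\E|\mathcal R(x)|^p\le k^{-2+o(1)}$ and $\N(\mathcal R(x))\le k^{-3+o(1)}$, uniformly in $x$.
\end{proposition}

It remains to find the law of the cell variables. For $n$ a power of $2$ we set
\[
F(w):=e^{-w}-1+w,\qquad \nu_n:=\frac{\bbP(\xi_n\in\cdot)}{n|B_n|},\qquad \psi_n(\theta):=\int F(\theta z)\,\nu_n(\dd z).
\]
Recalling \eqref{kappa}, let $\cA_k$ be the image of $\kappa z^p\ind_{\{z>n^{d/2}\}}\nu_n(\dd z)$ under $z\mapsto\frac2d\log z$. We smooth it by setting
\[
G_k:=\cA_k*\varphi,\qquad \varphi(x):=\frac{d}{2\Gamma(-p)}\,e^{pdx/2}F(e^{-dx/2}).
\]
Here $\varphi$ is a probability density with exponential tails. On $\{\xi_n\le n^{d/2}\}$ we have $|\xi_n|\le|B_n|$, and thus $F(\theta\xi_n)\le C(\theta|B_n|)^{2-p}|\theta\xi_n|^p$ when $\theta|B_n|\le1$. Together with \eqref{xibounds} below, this gives
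\begin{equation}\label{psiG}
\theta^{-p}\psi_n(\theta)=\tfrac12c_d\Gamma(-p)\,G_k(y)+O(L^{-1})\qquad\text{for }\theta=e^{-dy/2},\quad y\ge k+\tfrac12(\log k)^3 .
\end{equation}
For real $s$, let $n$ be the largest power of $2$ with $\log n\le s$. We set $G_s:=G_{\log n}$, $\mathsf M_s:=M(n)$ and
\[
g_s(x):=G_s(s+x)\ind_{\{x\ge0\}} .
\]
The core of the paper is that $g$ solves the integrated form of \eqref{DR}, with a small error.

\begin{proposition}\label{renorm}
We have
\begin{equation}\label{gbounds}
\sup_xg_s(x)\le C\mathsf M_s^{-2},\qquad \int e^{cx/\mathsf M_s}g_s(x)\dd x+\sup_xe^{cx/\mathsf M_s}g_s(x)\le C\mathsf M_s^{-1}.
\end{equation}
Moreover, as $s\to\infty$, uniformly in $s'\ge s$ and $x\ge(\log s')^3$,
\begin{equation}\label{mild}
g_{s'}(x)=g_s(x+s'-s)+\int_s^{s'}(g_t*g_t)(x+s'-t)\,\dd t+O(s^{-5/2+o(1)}).
\end{equation}
\end{proposition}

The last step selects the solution, by means of a Liouville theorem.

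\begin{proposition}\label{profile}
$\displaystyle\lim_{s\to\infty}\ \sup_{x\ge(\log s)^3}\big|s^2g_s(x)-2e^{-2x/s}\big|=0$.
\end{proposition}

\subsection{Proof of Theorem \ref{main} for $\cX_n$}

By linearity it suffices to consider finitely many pairs $(t_i,f^i)$ with $f^i\ge0$. Choose $\tau$ with $\log(n/\tau)=(\log k)^4+O(1)$, and use cells with $t_b\in\tau\Z$. Let $n_i:=\lfloor t_in\rfloor$, and take $m_i\sim n/L$ such that $\tau$ divides $n_i-m_i$.

By Lemma~\ref{square}(d) below, erasing the environment in $(-n_i,m_i-n_i]$ changes $\cX_n(t_i,f^i)$ by $O(L^{-c})$ in $L^p$. Proposition~\ref{linear} then gives
\[
\cX_n(t_i,f^i)=\sum_bh^i_b\,\xi_b+o(k^{-2/p})\quad\text{in probability},\qquad h_b^i:=(f^i_nP_{n_i+t_b})(x_b)\,\ind_{\{m_i-n_i\le t_b<0\}}.
\]
For $\lambda_i\ge0$ set $\theta_b:=k^{2/p}\sum_i\lambda_ih^i_b$. By independence,
\[
\log\E\,e^{-\sum_b\theta_b\xi_b}=\sum_b\log\big(1+\tau|B_\tau|\psi_\tau(\theta_b)\big).
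\]
Since $\theta_b\le Ck^{2/p}n^{-d/2}$, both \eqref{psiG} and Proposition~\ref{profile} apply at scale $\tau$. They give $\psi_\tau(\theta_b)\le Ck^{-2}\theta_b^p$ for all $b$. They also give $\psi_\tau(\theta_b)\sim c_d\Gamma(-p)k^{-2}\theta_b^p$, uniformly over the cells with $\theta_b\ge n^{-d/2}$. As $n^{pd/2}=n^{1+d/2}$, we are left with a Riemann sum, which converges to
\[
c_d\Gamma(-p)\int_0^\infty\int_{\R^d}\Big(\sum_i\lambda_i(\varrho_{t_i-s}*f^i)(y)\ind_{\{s<t_i\}}\Big)^p\dd y\,\dd s .
\]
The variables $k^{2/p}\cX_n(t_i,f^i)$ are tight, by Proposition~\ref{apriori}(i) and Theorem~\ref{moment}. The convergence of the Laplace transforms on an orthant identifies the limit. Since $2/p=2d/(d+2)$, this is the claim. \qed

\section{Proof of Proposition \ref{apriori}}\label{secA}

\subsection{Martingale estimates}

In this subsection $r\in[1+\frac1d,2]$, and the constants do not depend on $r$. For a function $\phi$ of the path $(X_0,\dots,X_n)$ we set
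\[
\bW_n[\phi]:=\sum_xE_x\Big[\phi(X)\Big(\prod_{i=1}^n\zeta_{i,X_i}-1\Big)\Big].
\]
Item (a) below is an $L^r$ version of \cite[Lemma 2.1]{L25}. The device of erasing a slice of the environment, as in (d), is taken from \cite{J_JEMS,JL_LLT}.

\begin{lemma}\label{square}
Let $f\in\ell^1$.
\begin{itemize}
\item[(a)] If $|\phi(X)|\le f(X_0)$, then $\|\bW_n[\phi]\|_r\le C\|\bW_n(f)\|_r$.
\item[(b)] If $f\ge0$, then $\E|\bW_n(f)|^r\ge cM_r(n)|f|_2^r$.
\item[(c)] $\E|fZ_{0,n}|_r^r\le CM_r(n)|f|_r^r$ and $\E|\bW_n(f)|^r\le CnM_r(n)|f|_r^r$.
\item[(d)] For $m\le n$, $\E|\langle f,V_{0,n}-P_mV_{m,n}\rangle|^p\le CmM(n)^2|f|_p^p$.
\end{itemize}
\end{lemma}

\begin{proof}
Telescoping the product gives
\[
\bW_n[\phi]=\sum_{t=1}^n\sum_y h_t^\phi(y)(\zeta_{t,y}-1),\qquad h^\phi_t(y):=\sum_xE_x\Big[\phi(X)\prod_{i<t}\zeta_{i,X_i};X_t=y\Big].
\]
This is a martingale when the sites are revealed one by one. By Burkholder's inequality, $\|\bW_n[\phi]\|_r$ is comparable to $\|Q(\phi)^{1/2}\|_r$, where $Q(\phi):=\sum_{t,y}h^\phi_t(y)^2(\zeta_{t,y}-1)^2$. Under the assumption of (a) we have $|h^\phi_t|\le h_t^f=fZ_{0,t-1}P_1$, which proves (a).

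If $f\ge0$ then $Q(f)\ge\sum_xf(x)^2Q(\delta_x)$. The reverse Minkowski inequality in $L^{r/2}$ gives $\|\bW_n(f)\|_r\ge c|f|_2\|W_n-1\|_r$. Since $\|W_n-1\|_r\ge\|W_1-1\|_1>0$, we obtain (b).

By H\"older's inequality, $|fZ_{0,n}(y)|^r\le U_{0,n}(y)^{r-1}\sum_x|f(x)|^rZ_{0,n}(x,y)$. By translation invariance,
\[
\sum_y\E[U_{0,n}(y)^{r-1}Z_{0,n}(x,y)]=\E[U_{0,n}(0)^r]\le CM_r(n).
\]
This is the first bound in (c), and the second follows from \eqref{vbe}.

Given $V_{m,n}$, the variable in (d) is $\bW_m[\phi]$ with $\phi=f(X_0)V_{m,n}(X_m)$. Here $h^\phi_t$ is the product of the independent fields $h^f_t$ and $P_{m-t}V_{m,n}$. So (d) follows from \eqref{vbe} and (c).
\end{proof}

For the polymer started from a probability $\mu$, let $\vartheta_t:=W_t(\mu)/W_{t-1}(\mu)$ and $I_t:=|h_t^\mu|_2^2/W_{t-1}(\mu)^2\le1$. Given $\cF_{t-1}$, the ratio $\vartheta_t$ is a convex combination of independent copies of $\zeta$. Its variance is a constant times $I_t$, its centered fourth moment is at most $CI_t^2$, and its negative moments are bounded. Using the Paley--Zygmund and Cauchy--Schwarz inequalities we get, conditionally on $\cF_{t-1}$,
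\begin{equation}\label{onestep}
\E[(\vartheta_t-1)^2\wedge1]\ge cI_t,\qquad \E[\vartheta_t^3;\vartheta_t>2]\le CI_t,\qquad \E[\vartheta_t^{-1}]\le1+CI_t .
\end{equation}
The first bound implies $\E[\vartheta_t^r]\ge1+cI_t$ and $\E[\vartheta_t^{1/2}]\le1-cI_t$.

The next lemma is a martingale form of Gehring's lemma \cite{G73}.

\begin{lemma}\label{gehring}
There is $c>0$ such that $p_n:=p+c/M(n)$ satisfies $p_n\le 2$ and $M_{p_n}(n)\le2M(n)$.
\end{lemma}

\begin{proof}
Let $r=p+\varepsilon\le2$ and $W_t^*:=\max_{i\le t}W_i$. We use $W_n^r\le W_n^p(W_n^*)^\varepsilon$ and $\E[W_n^p|\cF_t]\le M(n)W_t^p$ to get
\[
M_r(n)\le M(n)\Big(1+\sum_{t=1}^n\E\big[W_t^p\big((W^*_t)^\varepsilon-(W^*_{t-1})^\varepsilon\big)\big]\Big).
\]
The variable in the last expectation is at most $\varepsilon(W_t^*)^r\log(W^*_t/W^*_{t-1})$. If $W_t^*\le2W^*_{t-1}$, this is at most $2\varepsilon((W^*_t)^r-(W^*_{t-1})^r)$. Otherwise it is at most $\varepsilon W_{t-1}^r\vartheta_t^3\ind_{\{\vartheta_t>2\}}$, whose mean is at most $C\varepsilon\E[W_t^r-W_{t-1}^r]$ by \eqref{onestep}. With Doob's inequality we obtain $M_r(n)\le M(n)(1+C\varepsilon M_r(n))$, and we take $\varepsilon=c/M(n)$.
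\end{proof}

Let $\Delta(X):=\max_{t\le n}|X_t-X_0|$, and let $W_n^{>R}$ be the part of $W_n$ coming from paths with $\Delta>R$. Interpolating between $L^1$ and $L^{p_n}$ gives
\begin{equation}\label{far}
\E[(W_n^{>R})^p]\le CM(n)\exp\big(-cR^2/(nM(n))\big).
\end{equation}

\begin{lemma}\label{crude}
If $|\phi(X)|\le f(X_0)(1+\Delta(X)/\sqrt n)^{2d}$, then $\E|\bW_n[\phi]|^p\le CM(n)^Cn|f|_p^p$. The same holds with $f(X_n)$ in place of $f(X_0)$.
\end{lemma}

\begin{proof}
Write $M=M(n)$ and $a_i:=2^iM\sqrt n$. Split $\phi=\sum_{i\ge0}\phi_i$ according to the smallest $i$ such that $\Delta\le a_i$. In $\bW_n[\phi_i]$, starting points at distance more than $4a_i$ contribute independently. We divide $\Z^d$ into $O(a_i^d)$ sublattices and apply \eqref{vbe} on each. Since $d(p-1)=2$, \eqref{far} gives
\[
\E|\bW_n[\phi_i]|^p\le Ca_i^2\,(2^iM)^{2dp}\,Me^{-c4^i}\,|f|_p^p .
\]
It remains to sum the $L^p$ norms over $i$. For $f(X_n)$ we decompose according to the endpoint instead.
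\end{proof}

The next lemma gains a factor $M(n)$ when passing from strong to weak moments. It rests on the fact that, beyond $\beta_2$, the partition function cannot move without localizing. This idea goes back to \cite{CH06,Y10}, and was used for tail estimates in \cite{J22,JL_ASENS,JL_tail}.

\begin{lemma}\label{gain}
For $f\ge0$, $r\le p$ and $u>0$,
\[
\bbP\Big(\max_{t\le n}|\bW_t(f)|>u\Big)\le Cu^{-r}K,\qquad\text{where}\quad K:=\E|\bW_{2n}(f)|^r/M_r(n).
\]
\end{lemma}

\begin{proof}
Let $J_t:=|fZ_{0,t}|_2^2$, $T:=\inf\{t\ge0:J_t>u^2\}$ and $\sigma:=T\wedge n$. Apply Lemma~\ref{square}(b) to $W_{\sigma+n}(f)-W_\sigma(f)$, conditionally on $\cF_\sigma$. By optional stopping, for every $u>0$,
\begin{equation}\label{Jtail}
\bbP(T\le n)\le CKu^{-r}.
\end{equation}
We may thus assume $J_0\le u^2$. Since $\E[\bW_\sigma(f)^2]\le C\Sigma$ with $\Sigma:=\E\sum_{t<\sigma}J_t$, by Doob's inequality it suffices to show that $\Sigma\le CKu^{2-r}$.

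By Theorem A(ii) and Cauchy--Schwarz, there is $t_0$ such that $\E|Z_{0,t_0}(0,\cdot)|_2^2\ge2$. Dropping the cross terms gives $\E[J_{t+t_0}|\cF_t]\ge2J_t$. We also have $\E[J_{t+1}^i|\cF_t]\le CJ_t^i$ for $i=1,2$. Hence
\[
2\Sigma\le\E\sum_{t<\sigma}J_{t+t_0}\le\Sigma+C\,\E J_\sigma .
\]
For any $A\ge1$,
\[
\E J_\sigma\le\E[J_n;J_n\le u^2]+Au^2\bbP(T\le n)+\frac{\E[J_T^2;T\le n]}{Au^2}.
\]
The first two terms are at most $CAKu^{2-r}$, by \eqref{Jtail} used at all levels below $u$. The third is at most $C\Sigma/A$, because $\E[J_T^2;T\le n]\le C\E\sum_{t<\sigma}J_t^2\le Cu^2\Sigma$. We conclude by taking $A$ large.
\end{proof}

\begin{lemma}\label{Dlemma}
For every probability $\mu$ and all $m,n\ge1$,
\begin{gather}
cD_n(\mu)\le\E[W_n(\mu)^r]-1\le CM_r(n)D_n(\mu),\label{D1}\\
D_n(\mu)\le D_n(q_m)+CD_m(\mu)^c.\label{D2}
\end{gather}
\end{lemma}

\begin{proof}
The middle term of \eqref{D1} is the mean of $w^r-1-r(w-1)$ at $w=W_n(\mu)$. This function dominates $c\Phi(w-1)$, which gives the lower bound. Let $\sigma$ be the first time at which $W_t(\mu)>2$, or $n$ if that is smaller. Conditioning at $\sigma$ bounds the middle term by $CM_r(n)\E[\bW_\sigma(\mu)^2]$. Before $\sigma$, \eqref{onestep} shows that the conditional variance of each step is at most $C$ times the conditional increase of $\Phi(\bW_t(\mu))$. So $\E[\bW_\sigma(\mu)^2]\le CD_n(\mu)$, which proves \eqref{D1}.

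For \eqref{D2}, convexity and the Lipschitz property of $\Phi$ give
\[
D_n(\mu)\le D_{m+n}(\mu)\le D_n(q_m)+\E\big|\langle\mu Z_{0,m}-\mu P_m,V_{m,m+n}\rangle\big|.
\]
We truncate $V_{m,m+n}$ at level $A$, and apply Lemma~\ref{square}(a) to the bounded part with $r=1+\frac1d$. The last term is then at most $CA\|\bW_m(\mu)\|_r+CA^{1-p}$. Now $\|\bW_m(\mu)\|_1\le CD_m(\mu)^{1/2}$, and $\bW_m(\mu)$ is bounded in $L^{r'}$ for $r<r'<p$. So $\|\bW_m(\mu)\|_r\le CD_m(\mu)^c$ by interpolation, and we optimize in $A$.
\end{proof}

\subsection{Proof of (i)}

Let $V^R(x)$ be the part of $V_{0,n}(x)$ coming from paths with $\Delta\le R$. By Lemma~\ref{crude} we can fix $K\ge1$ such that, with $\rho(n):=\lceil\sqrt n\,M(n)^K\rceil$,
\begin{equation}\label{cut}
\E\big|\bW_n(f)-\langle f,V^{\rho(n)}-\E V^{\rho(n)}\rangle\big|^p\le M(n)^{-3}n|f|_p^p .
\end{equation}
We first show that very large weights are rare. Otherwise the polymer would find them at later times, and the tail of $W_\infty$ would be too heavy.

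\begin{lemma}\label{rare}
Let $n\le n'$ and $R\le\rho(n')$, and set $S:=\sum_{|x|\le2R}V^R(x)$, with time horizon $n$. There is a constant $C_0$ such that
\[
\E[S^p;S>C_0\rho(n')^d]\le CnR^d/M(n').
\]
\end{lemma}

\begin{proof}
Let $\rho:=\rho(n')$ and $\Pi(\mu):=\bbP(\sup_tW_t(\mu)>2)$. For $r<p$, letting the horizon tend to infinity in Lemma~\ref{gain} gives $\Pi(\mu)\le C\E[W_\infty(\mu)^r]/M_r(\infty)$. By the Markov property, $\E[W_{n'}^r\Pi(\mu_{n'})]\le C$. The constant does not depend on $r$, so this also holds for $r=p$.

Apply Markov's inequality under the probability $W_{n'}^p\dd\bbP/M(n')$, and use \eqref{far}. We find a deterministic probability $\mu$ with
\[
\Pi(\mu)\le C/M(n')\qquad\text{and}\qquad\mu(|x|\le\rho)\ge\tfrac12 .
\]
We average $\mu$ with its shift by a unit vector, which at most doubles $\Pi(\mu)$. Then, for $t\ge\rho^2$ and $|x|\le3\sqrt t$, Theorem A(iii) and the local limit theorem for $X$ give
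\begin{equation}\label{PZ}
\E[\mu Z_{0,t}(x)]\ge ct^{-d/2},\qquad\|\mu Z_{0,t}(x)\|_{1+1/d}\le Ct^{-d/2}.
\end{equation}

Consider the points $a=(t,y)$ with $t\in n\Z$, $t\ge\rho^2$, $y\in7R\Z^d$ and $|y|\le\sqrt t$. Let $V_a^R$ and $S_a$ be the corresponding translates of $V^R$ and $S$. The events $E_a:=\{S_a>At^{d/2}\}$ are independent. We have
\[
W_{t+n}(\mu)\ge\sum_{|x|\le2R}\mu Z_{0,t}(y+x)V_a^R(x).
\]
Given the environment after time $t$, this sum has mean at least $ct^{-d/2}S_a$ and $L^{1+1/d}$ norm at most $Ct^{-d/2}S_a$, by \eqref{PZ}. If $A$ is a large constant, the Paley--Zygmund inequality gives $\bbP(W_{t+n}(\mu)>2\,|\,E_a)\ge c_0>0$.

By Bonferroni's inequality, every finite partial sum $\Sigma$ of $\sum_a\bbP(E_a)$ satisfies $c_0\Sigma-\Sigma^2\le\Pi(\mu)$. Each single term is at most $\Pi(\mu)/c_0$, which is small. Adding the terms one at a time, we see that the whole sum is at most $2\Pi(\mu)/c_0$. Therefore
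\[
\frac1{nR^d}\int_{2\rho^2}^\infty t^{d/2}\,\bbP(S>At^{d/2})\,\dd t\le\frac C{M(n')}.
\]
With $z=At^{d/2}$, the measure $t^{d/2}\dd t$ is proportional to $z^{p-1}\dd z$, and the lemma follows.
\end{proof}

Let $\alpha(n)$ and $w(n)$ be the suprema of $\E|\bW_n(f)|^p$ and of $\N(\bW_n(f))$ over $f\ge0$ with $n|f|_p^p\le1$. Writing $M=M(n)$, we claim that
\begin{equation}\label{alphaw}
\alpha(n)\le C/M+Cw(n)\log M.
\end{equation}
By Lemma~\ref{square}(d) with $m=\lfloor nM^{-3}\rfloor$ we may replace $f$ by $fP_m$. So we may assume $|f|_\infty\le CM^{2d}n^{-d/2}$. Take $R=\rho(n)$, let $f^i$ be the restrictions of $f$ to the cubes of a tiling of side $R$, and set $Y_i:=\langle f^i,V^R-\E V^R\rangle$. By \eqref{cut} it suffices to bound $\E|\sum_i Y_i|^p$. The $Y_i$ split into $4^d$ families of independent variables. We cut each $Y_i$ at the levels $M^{-9}$ and $z:=C_0R^d|f|_\infty\le M^C$, and recenter the three parts.

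The small parts have total variance at most $CM^{-9(2-p)}\sum_i\E|Y_i|^p\le CM^{-2}$, by Lemma~\ref{square}(a,c). The intermediate parts contribute at most $C(w(n)+M^{-3})\log M$, by \eqref{weakfacts}, \eqref{vbe} and \eqref{cut}.

For the large parts, taking $C_0\ge1$, the event $|Y_i|>z$ implies $z<Y_i\le\langle f^i,V^R\rangle$. Let $S':=\sum_{|x|\le R}V^R(x)$. H\"older's inequality and translation invariance give
\[
\E[|Y_i|^p;|Y_i|>z]\le|f^i|_p^p\,\E[V^R(0)(S')^{p-1};S'>C_0R^d]\le|f^i|_p^p\,R^{-d}\,\E[S^p;S>C_0R^d].
\]
By Lemma~\ref{rare} the sum over $i$ is at most $C/M$. This proves \eqref{alphaw}.

Lemma~\ref{gain} gives $w(n)\le C\alpha(2n)/M(n)$. Since $M(n)\le M(2n)\le M(n)^2$ and $M(n)\to\infty$, we obtain $w(n)\le CM(n)^{-2}+\frac14w(2n)$ for large $n$. By Lemma~\ref{square}(c), $w(n)\le CM(n)\le Cn$, so we can iterate indefinitely. Hence $w(n)\le CM(n)^{-2}$, and then $\alpha(n)\le C/M(n)$ by \eqref{alphaw}. \qed

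\subsection{Proof of (ii), (iii) and (iv)}

Write $M^{(j)}:=M(2^j)$. By (i), and by Lemma~\ref{square}(c) with the exponent of Lemma~\ref{gehring},
\begin{equation}\label{eta}
\eta_j\le C\min\big((M^{(j)})^{-2},\,M^{(j)}e^{-cj/M^{(j)}}\big)\le j^{-2+o(1)}.
\end{equation}

\emph{Step 1: increments of the martingale.} We use a recursion in the spirit of \cite{JL_LLT}. Fix $r<p$ close to $p$, and set $\gamma:=r/p$ and $\delta_j:=\|W_{2^j}-W_{2^{j-1}}\|_r$. Let $t=2^{j-2}$ and $\ell=t/2$. Averaging over the environment up to time $\ell$ in Theorem A(iii) shows that $q_\ell Z_{\ell,t}$ is close to $U_{\ell,t}\,q_t$. With the Gaussian bound, this gives
\[
Z_{0,t}(0,\cdot)=W_\ell\;q_\ell Z_{\ell,t}+e,\qquad \sum_x\|e(x)\|_r=o(1).
\]
We pair this identity with $V_{t,4t}-V_{t,2t}$, which is independent of $e$, and obtain
\[
\delta_j\le C\|\bW_{4t}(q_\ell)\|_r+o(1)\|W_{3t}-W_t\|_r\le C\eta_j^{1/p}+o(1)(\delta_{j-1}+\delta_j).
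\]
Here we used Lemma~\ref{square}(a), and the fact that $q_\ell$ is at most $C$ times an average of translates of $\pi_j$. Hence $\delta_j^r\le C\eta_j^\gamma+\frac12\delta_{j-1}^r$ for large $j$. By Jensen's inequality and \eqref{vbe}, for $l\ge i$ and $i-h$ large,
\begin{equation}\label{incr}
\E|\bW_{2^l}(q_{2^i})|^r\le\E|W_{2^{l+1}}-W_{2^i}|^r\le C\sum_{j=i-h}^{l+1}\eta_j^\gamma+C2^{-h}.
\end{equation}

\emph{Step 2: increments of $1/M$.} Let $m\le n\le N$ be powers of $2$. By the lower bound in \eqref{D1},
\begin{equation}\label{pigeon}
\sum_{t\in m\Z\cap[0,n-m]}\E[W_t^pD_m(\mu_t)]\le CM(n).
\end{equation}
Choose $t$ whose term is at most $CM(n)m/n$. The upper bound in \eqref{D1} gives $M(N)-M(t)\le CM(N)\E[W_t^pD_N(\mu_t)]$. We divide by $M(t)M(N)$, and use \eqref{D2} and Jensen's inequality:
\[
\frac1{M(n)}-\frac1{M(N)}\le CD_N(q_m)+C\big(M(n)m/n\big)^c .
\]
Since $\Phi(w)\le|w|^r$, \eqref{incr} yields, for $l\ge i$ and $i-2h$ large,
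\begin{equation}\label{star}
\frac1{M^{(i)}}-\frac1{M^{(l)}}\le C\sum_{j=i-2h}^{l+1}\eta_j^\gamma+CM^{(i)}2^{-ch}.
\end{equation}
Take $h=\lfloor i/4\rfloor$ and let $l\to\infty$. As $\gamma<1$ is arbitrary, \eqref{eta} gives $M^{(i)}\ge i^{1-o(1)}$.

\emph{Step 3: the upper bound.} Let $i_a:=\min\{i:M^{(i)}\ge2^a\}$. We first show that $i_{a+1}-i_a\ge3a^2$ infinitely often. If not, then $i_a\le Ca^3$. So for each $n$ there is $n'\ge n$ with $M(n')\ge n^{d+1}$ and $\log n'\le C(\log n)^3$. We apply Lemma~\ref{rare} with $R=n$, for which $S\ge W_n$. With \eqref{trunc} we get $M(n)\le C\log\rho(n')\le C(\log n)^3$. This contradicts $i_a\le Ca^3$.

Now suppose that $i_{a+1}-i_a\ge3a^2$ for a large $a$. We use \eqref{star} with $i=i_{a+1}-1$, $l=i_{a+2}$ and $h=a^2$. All the $\eta_j$ involved are at most $C4^{-a}$, so
\[
2^{-a-2}\le C(i_{a+2}-i_{a+1}+3a^2)4^{-a\gamma}+C2^{a-ca^2}.
\]
Thus $i_{a+2}-i_{a+1}\ge c2^{a(2\gamma-1)}\ge3(a+1)^2$. By induction this holds for all larger $a$. Hence $M^{(i)}\le i^{1+o(1)}$, which proves (ii).

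If $\eta_j=O(j^{-2-c})$, the argument at the end of Step 2 would give $M^{(i)}\ge i^{1+c-o(1)}$. This proves (iv).

In the setting of (iii), \eqref{eta} and \eqref{incr} give $D_n(q_m)\le\E|\bW_n(q_m)|^r\le k^{-2r/p+o(1)}$ for every $r<p$ close to $p$. Here convexity allows us to round $m$ down and $n$ up to powers of $2$. The second bound of (iii) follows from \eqref{D1} and the inequality $|w-1|^p\le|w-1|^r+C(w^p-1-p(w-1))$ for $w\ge0$. \qed

\medskip

From now on, any fixed power of $M(n)$ is $L^{o(1)}$. We apply Lemma~\ref{crude} to the paths that exit the cube of $B_n$, with $f(x)=\ind_{B_n}(x)(1+\operatorname{dist}(x,\partial)/\sqrt n)^{-2d}$, where $\partial$ is the boundary of the cube. This gives the first of the following bounds, and the other two then follow from (i):
\begin{equation}\label{xibounds}
\E|\xi_n-\bW_n(\ind_{B_n})|^p\le L^{-c}n|B_n|,\qquad\E|\xi_n|^p\le\frac{Cn|B_n|}{M(n)},\qquad\N(\xi_n)\le\frac{Cn|B_n|}{M(n)^2}.
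\end{equation}

\section{Proof of Proposition \ref{linear}}\label{secB}

The position of the spatial tiling plays no role, so we take $x=0$. Let $t$ range over $\{m,m+\tau,\dots,n-\tau\}$ and set $v_t:=V_{t+\tau,n}-1$. Telescoping $\langle q_t,V_{t,n}\rangle$ gives
\[
\langle q_m,V_{m,n}\rangle-1=\sum_t\langle q_t,V_{t,t+\tau}-1\rangle+\sum_t\langle q_t,(Z_{t,t+\tau}-P_\tau)v_t\rangle .
\]
The terms of index $t$, and all the approximations of them below, depend on the environment after time $t$. They are centered given the environment after time $t+\tau$. We can thus add up errors using \eqref{vbe}, and
\[
\sum_t\tau|q_t|_p^p\le C\log(n/m)=k^{o(1)}.
\]
In particular, an error with $p$-th moment at most $L^{-c}\tau|q_t|_p^p$ can be ignored. We use the standard bound $|q_t(y)-q_t(y')|\le Ct^{-(d+1)/2}(1+|y|/\sqrt t)^{-2d}$, valid for $y,y'$ of equal parity with $|y-y'|\le2$. Note that $R_\tau\le2\sqrt t/L$.

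In the first sum, we replace the term of index $t$ by $\sum_{b:t_b=t}q_t(x_b)\xi_b$. The error is covered by Lemma~\ref{crude}, with
\[
f(y)=|q_t(y)-q_t(x_{b(y)})|+q_t(y)\big(1+\operatorname{dist}(y,\partial)/\sqrt\tau\big)^{-2d}.
\]
Here $b(y)$ is the cell of $y$, and $\partial$ is the union of the boundaries of the cubes. Since $|f|_p\le L^{-c}|q_t|_p$, this error can be ignored.

In the second sum, we first move the factor $q_t$ from the starting point of the path to its endpoint. This replaces the term of index $t$ by $\langle U_{t,t+\tau}-1,q_tv_t\rangle$. As $\tau$ is even, both points have the same parity. Given $v_t$, the error is covered by the endpoint version of Lemma~\ref{crude}, with
\[
f(y)=C|v_t(y)|\sqrt{\tau/t}\;t^{-d/2}(1+|y|/\sqrt t)^{-2d}.
\]
Since $\E|v_t(y)|^p\le CM(n)$, it can be ignored.

The last $v_t$ vanishes. We replace the other ones by $\tilde v_t:=P_{\tau'}V_{t+\tau+\tau',n}-1$, where $\tau':=\lfloor\tau/L\rfloor$. By Lemma~\ref{square}(d), applied given $U_{t,t+\tau}$, the error has $p$-th moment at most $C\tau'M(n)^3|q_t|_p^p$. It can be ignored too.

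By Proposition~\ref{apriori}(iii), $\E|\tilde v_t(y)|^p\le k^{-1+o(1)}$. By time reversal, Proposition~\ref{apriori}(i) applies to $U_{t,t+\tau}$, with $\tau-1$ in place of $\tau$; the extra layer of weights only adds $C|f|_p^p$. Applying it given $\tilde v_t$, we get
\[
\E|\langle U_{t,t+\tau}-1,q_t\tilde v_t\rangle|^p\le k^{-2+o(1)}\tau|q_t|_p^p,\qquad
\N\big(\langle U_{t,t+\tau}-1,q_t\tilde v_t\rangle\big)\le k^{-3+o(1)}\tau|q_t|_p^p .
\]
Summing over $t$ completes the proof. \qed

\section{Proof of Proposition \ref{renorm}}\label{secC}

\subsection{The bounds \eqref{gbounds}}

By \eqref{xibounds}, $\cA_k$ has total mass at most $C/M(n)$ and gives mass at most $C/M(n)^2$ to unit intervals. Let $\mu$ be uniform on $B_n$. Lemma~\ref{gehring}, \eqref{D1}, \eqref{weakfacts} and Proposition~\ref{apriori}(i) give
\[
\E[W_n(\mu)^{p_n};W_n(\mu)>2]\le CM(n)\,\N(\bW_n(\mu))\le Cn|B_n|^{1-p}/M(n).
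\]
We have $\xi_n\le|B_n|W_n(\mu)$, and the values $|\xi_n|\le2|B_n|$ are controlled by \eqref{xibounds}. Hence
\[
\E|\xi_n|^{p_n}\le Cn|B_n|\,|B_n|^{p_n-p}/M(n).
\]
Since $|B_n|^{p_n-p}\le Cn^{(p_n-p)d/2}$, this means that $\int e^{c(y-k)/M(n)}\cA_k(\dd y)\le C/M(n)$. Convolving with $\varphi$ gives \eqref{gbounds}.

\subsection{Doubling the scale}

Let $n$ be a power of $2$. Choose powers of $2$ with $m\in[n/L,2n/L)$ and $\tau\in(n/(2L^5),n/L^5]$. Let $z_*:=n^{d/2}L^A$, where $A$ is a large constant, and set
\[
\chi_n(t):=\frac{\min(t,2n-t)_+}{2n}=\Big(1-\frac t{2n}\Big)_+-\Big(1-\frac tn\Big)_+ .
\]

\begin{lemma}\label{double}
Uniformly in $\theta=e^{-dy/2}$ with $y\ge k+(\log k)^3$,
\[
\psi_{2n}(\theta)-\psi_n(\theta)=\frac12\int_0^\infty\!\chi_n(t)\dd t\int_{\R^d}\!\dd x\iint_{z,z'>z_*}\!F\big(2\theta\varrho_t(x)zz'\big)\nu_\tau(\dd z)\nu_\tau(\dd z')+O(k^{-7/2}\theta^p).
\]
\end{lemma}

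\begin{proof}
Let $B:=B_{2n}$ and $\varepsilon:=\theta^pn|B|$. Both $\varepsilon$ and $\theta|B|$ are smaller than any power of $1/L$. We have to compute $\E F(\theta\xi_{2n})$ up to $O(k^{-7/2}\varepsilon)$.

We use two inequalities, the first of which requires $Y\ge-1$ and $Y+Y'\ge-1$:
\begin{equation}\label{taylor}
\E|F(Y+Y')-F(Y)-F'(Y)Y'|\le C\N(Y'),\qquad \E[(1\wedge|Y|)|Y'|]\le C\N(Y)^{1-\frac1p}\N(Y')^{\frac1p}.
\end{equation}
The first follows from \eqref{weakfacts}. For the second, integrate $\E[|Y'|;|Y|>a]\le C\N(Y')^{1/p}\bbP(|Y|>a)^{1-1/p}$ over $a\in(0,1)$.

Call a variable \emph{negligible} if its $p$-th moment is at most $L^{-c}n|B|$. The variables to which we apply $F(\theta\,\cdot)$ below are all at least $-2|B|$, and have weak moment at most $Cn|B|$. By \eqref{taylor}, a negligible modification then changes $\E F(\theta\,\cdot)$ by $O(L^{-c}\varepsilon)$.

\emph{Step 1: cutting in the middle.} Realize $\xi_{2n}$ with paths indexed by $[-n,n]$. We replace the constraints on the path by the single constraint that it lies in $B$ at time $0$. This only affects paths that cross the boundary of the cube, so the change is negligible by Lemma~\ref{crude}. We add the weights at time $-n$ and erase those at time $0$. By \eqref{vbe} and the argument for Lemma~\ref{square}(c), each layer costs at most $CM(2n)^2|B|$ in $p$-th moment. Finally we erase the weights at all times in $[-m,m]$, which is negligible by two applications of Lemma~\ref{square}(d).

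Let $v:=P_mV_{m,n}-1$, and let $u$ be its mirror image in time, which is an independent copy of $v$. Up to a negligible variable, $\xi_{2n}$ equals
\[
\sum_{x\in B}\big((1+u(x))(1+v(x))-1\big)=Y_1+Y_2+J,\qquad Y_1:=\sum_Bu,\quad Y_2:=\sum_Bv,\quad J:=\sum_Buv .
\]
By Lemma~\ref{square}(d) and \eqref{xibounds}, $Y_1+Y_2$ is, up to a negligible variable, a sum of $2|B|/|B_n|$ independent copies of $\xi_n$. Since $1+\E F(\theta\,\cdot)$ is multiplicative over independent centered variables,
\begin{equation}\label{singles}
\E F(\theta(Y_1+Y_2))=2n|B|\psi_n(\theta)+O(L^{-c}\varepsilon).
\end{equation}

\emph{Step 2: keeping the large cells.} Set $\xi_b^+:=\xi_b\ind_{\{\xi_b>z_*\}}$ and
\[
v^+(x):=\sum_{b:\ m\le t_b<n}q_{t_b}(x_b-x)\xi_b^+,\qquad\bar v:=v^+-\E v^+.
\]
Define $u^+$ and $\bar u$ symmetrically. By \eqref{xibounds}, $\E v^+(x)\le Cnz_*^{1-p}=CL^{-2A/d}$. Using \eqref{weakfacts} between the levels $\tau^{d/2}$ and $z_*$, we also have $\E|\xi_b-\xi_b^+|^p\le k^{-2+o(1)}\tau|B_\tau|$. Proposition~\ref{linear} and \eqref{vbe} now give
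\[
\E|v(x)-\bar v(x)|^p\le k^{-2+o(1)},\qquad\E|\bar v(x)|^p\le k^{-1+o(1)}.
\]
Moreover, for deterministic $f$,
\[
\N(\langle f,v\rangle)+\N(\langle f,\bar v\rangle)\le k^{-2+o(1)}n|f|_p^p .
\]
For $v$ this is Proposition~\ref{apriori}(i). For $\bar v$ it follows from \eqref{vbe}, \eqref{xibounds} and the bound $\sum_{b:t_b=t}|fP_t(x_b)|^p\le C|f|_p^p/|B_\tau|$.

Let $\bar J:=\sum_B\bar u\bar v$, so that $J-\bar J=\sum_B(u-\bar u)v+\sum_B\bar u(v-\bar v)$. Conditioning on one half of the environment gives
\begin{equation}\label{Jbounds}
\N(\bar J)\le k^{-3+o(1)}n|B|,\qquad\N(J-\bar J)\le k^{-4+o(1)}n|B| .
\end{equation}
Note also that $J-\bar J$ is centered given either half. Let $J^+:=\sum_Bu^+v^+\ge0$. If $A$ is large, the bound on $\E v^+$ shows that $J^+-\bar J$ is negligible. So is the conditional mean of $J^+$ given either half.

\emph{Step 3: the cross terms.} Write $Y:=Y_1+Y_2$. Since $|F'(\theta(Y+J^+))-F'(\theta Y)|\le C(1\wedge\theta J^+)$, \eqref{taylor} and \eqref{Jbounds} give
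\[
\E F(\theta(Y+J))=\E F(\theta(Y+J^+))+\E[F'(\theta Y)\,\theta(J-\bar J)]+O(k^{-3-1/p+o(1)}\varepsilon).
\]
The error is admissible because $1/p>1/2$. We have
\[
F'(\theta Y)=F'(\theta Y_1)+F'(\theta Y_2)-F'(\theta Y_1)F'(\theta Y_2).
\]
The first two terms do not contribute, by the centering of $J-\bar J$. The third is at most $C(1\wedge\theta^2|Y_1Y_2|)$ in absolute value, and $\N(\theta^2Y_1Y_2)\le C\varepsilon^2$. By \eqref{taylor} it contributes $O(\varepsilon^{2-1/p})$.

Next we use the identity $F(a+b)=F(a)+F(b)+F'(a)F'(b)$. We have
\[
\E|F'(\theta Y)F'(\theta J^+)|\le C\sum_{i=1,2}\E[(1\wedge\theta|Y_i|)\,\theta J^+].
\]
This is $O(L^{-c}\varepsilon)$, as we see by conditioning on the half that determines $Y_i$ and using \eqref{taylor}. Combining with \eqref{singles},
\[
\E F(\theta\xi_{2n})=2n|B|\psi_n(\theta)+\E F(\theta J^+)+O(k^{-7/2}\varepsilon).
\]

\emph{Step 4: the pair term.} We index the cells of the negative half by their mirror images. Then
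\[
J^+=\sum_{b,b'}K(b,b')\,\xi_b^+\xi_{b'}^+,\qquad K(b,b'):=\sum_{x\in B}q_{t_b}(x_b-x)q_{t_{b'}}(x_{b'}-x),
\]
where $b$ and $b'$ belong to different halves. Cells at distance more than $R_{2n}$ from $B$ have a negligible total contribution, by Gaussian decay. With $C$ independent of $A$, at most $L^C$ cells remain, and
\[
K(b,b')\le L^Cn^{-d/2},\qquad\|\xi_b^+\|_p\le L^Cn^{d/2},\qquad\bbP(\xi_b^+\ne0)\le L^{C-A}.
\]
Consider the event that one half contains two nonzero cells. By Minkowski's inequality and independence, the restriction of $J^+$ to this event has $L^p$ norm at most $n^{d/2}L^{C-A/p}$. It is thus negligible for large $A$. Outside this event at most one term is nonzero. Hence
\[
\E F(\theta J^+)=\sum_{b,b'}\E F\big(\theta K(b,b')\xi_b^+\xi_{b'}^+\big)+O(L^{-c}\varepsilon).
\]

Since $F'(w)\le w^{p-1}$ for $w\ge0$, replacing $K$ by $K'$ changes a term by at most $\theta^p\|\xi_b^+\|_p^{2p}|K^p-K'^p|$. We replace $K(b,b')$ by $2\varrho_{t_b+t_{b'}}(x_{b'}-x_b)$ when $x_b\in B$ and $x_{b'}$ is even, and by $0$ otherwise. We then replace the sums by integrals, with $t_b$ and $t_{b'}$ ranging over $[0,n]$. The errors come from the boundary of $B$, the local limit theorem for $X$, the mesh, and the times below $m$. In $\ell^1$ norm for $K^p$, each is at most a fraction $L^{-c}$ of $\sum K^p\le Cn|B|(\tau|B_\tau|)^{-2}$. So the total cost is $O(L^{-c}\varepsilon)$.

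The even sites have density $\frac12$, and the image of Lebesgue measure on $[0,n]^2$ under $(t,t')\mapsto t+t'$ has density $2n\chi_n$. Dividing by $2n|B|$ gives the lemma.
\end{proof}

\subsection{Summing over scales}

Set $H_k:=\cA_k*G_k$, so that $H_k\le k^{-3+o(1)}$. Let $\varsigma$ be the law of $\frac2d\log(2\varrho_1(x))$ when $x$ has density $(2\varrho_1)^p/(2\kappa)$. It has a finite mean. By \eqref{psiG}, Lemma~\ref{double} reads
\begin{equation}\label{Gstep}
G_{k+\log2}(y)-G_k(y)=\int_\R\chi_n(e^t)\,(H_{\log\tau}*\varsigma)(y+t)\,\dd t+O(k^{-7/2}),\qquad y\ge k+(\log k)^3 .
\end{equation}
We have dropped the restriction to $z,z'>z_*$. It removes a mass $k^{-2+o(1)}$ from $\cA_{\log\tau}$, and so has an effect $k^{-4+o(1)}$. In particular the left-hand side of \eqref{Gstep} is $O(k^{-3+o(1)})$.

Let $|k'-k|\le\sqrt k$. Then both $G_{k'}$ and $G_{k'}\ind_{[k',\infty)}$ differ from $G_k$ by at most $k^{-2+o(1)}$ on $[k-2\sqrt k,k+2\sqrt k]$, and by at most $k^{-5/2+o(1)}$ elsewhere. The measures $\cA_{k'}$ and $G_{k'}(y)\dd y$ have mass at most $k^{-1+o(1)}$, and give at most $k^{-2+o(1)}$ to unit intervals. Using also $\cA_{k'}*G_k=\cA_k*G_{k'}$, we obtain, uniformly in $y$,
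\[
H_{k'}=H_k+O(k^{-7/2+o(1)}),\qquad (g_{k'}*g_{k'})(y-k')=(G_k*G_k)(y+k')+O(k^{-7/2+o(1)}).
\]

We now sum \eqref{Gstep} over the scales in $[k,k']$. The functions $\chi_n(e^t)$ telescope, and their sum is at bounded $L^1(\dd t)$ distance from $\ind_{[k,k']}$. Convolving $H_k$ with a fixed law of finite mean changes its integral over an interval by $O(\sup H_k)$. So we may replace $H_k*\varsigma$ by $H_k*\varphi=G_k*G_k$. This gives
\[
G_{k'}(y)-G_k(y)=\int_k^{k'}(g_t*g_t)(y-t)\,\dd t+O(k^{-3+o(1)}),\qquad y\ge k'+(\log k')^3 .
\]
An interval $[k,2k]$ is covered by $O(\sqrt k)$ such windows. Adding up the windows from $s$ to $s'$, with $y=s'+x$, proves \eqref{mild}. \qed

\section{Proof of Theorem \ref{moment} and of Proposition \ref{profile}}\label{secD}

\subsection{Proof of Theorem \ref{moment}}

Let $\m_i(s):=\int x^ig_s(x)\dd x$. By \eqref{gbounds}, $\m_i\le C_i\mathsf M_s^{i-1}$, and we know that $\mathsf M_s=s^{1+o(1)}$.

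For $s'\in[s,2s]$, let $\tilde g_{s'}$ be the right-hand side of \eqref{mild} without the error term. It solves $\partial_{s'}\tilde g=\partial_x\tilde g+g*g$ on $x>0$. We have $\int_0^\infty x^i|\tilde g_{s'}-g_{s'}|\le s^{i-3/2+o(1)}$. Indeed, we use \eqref{mild} on $[(\log s')^3,s^{1+o(1)}]$ and \eqref{gbounds} on the rest of the half-line.

We compute the moments of $\tilde g$ on successive dyadic intervals, and remove the jumps at the endpoints by linear corrections. This gives locally Lipschitz functions $\tilde\m_i=\m_i+O(s^{i-4/3})$ such that
\begin{align*}
\tilde\m_1'&=\m_0(2\tilde\m_1-1)+O(s^{-4/3}),\\
\tilde\m_2'&=2\m_0\tilde\m_2+2\m_1(\m_1-1)+O(s^{-1/3}),\\
\tilde\m_3'&=2\m_0\tilde\m_3+3\m_2(2\m_1-1)+O(s^{2/3}).
\end{align*}

We claim that $\int^\infty\m_0=\infty$. Suppose not. Then $\m_1$ converges and $\m_2=O(s)$. Since $\m_0\ge\m_1^2/\m_2$, the limit of $\m_1$ must be $0$. So $\m_1(\m_1-1)\le0$ eventually, and the second equation gives $\m_2=O(s^{2/3})$. Splitting the integral at $x=s^{8/9}$ gives $\m_0\le s^{-10/9+o(1)}$.

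The mass of $\cA_k$ is at most $C\m_0(k)$. With $\Lambda:=[0,R_n)^d$, \eqref{xibounds} then gives
\[
\E\big(W_n(\ind_\Lambda)-2|\Lambda|\big)_+^p\le k^{-10/9+o(1)}n|\Lambda|.
\]
The function $w\mapsto(w-2|\Lambda|)_+^p$ is superadditive on $\R_+$. For $n=2^{j+1}$ we pack $\Lambda$ with translates of the support of $\pi_j$, and obtain $\E(W_n(\pi_j)-CL^d)_+^p\le k^{-10/9+o(1)}$. Values of $|\bW_n(\pi_j)|$ below $CL^d$ contribute at most $k^{-2+o(1)}$ to its $p$-th moment, by \eqref{weakfacts}. Lemma~\ref{gain} then yields $\eta_j\le j^{-19/9+o(1)}$. This contradicts Proposition~\ref{apriori}(iv), and proves the claim.

Since $\m_1$ is bounded and $\int^\infty\m_0=\infty$, solving the first equation backward from infinity gives
\begin{equation}\label{half}
\m_1(s)=\tfrac12+O(s^{-1/3}).
\end{equation}
H\"older's inequality gives $\m_1^2\le\m_0\m_2$ and $\m_1^3\le\m_0^2\m_3$. Hence $\m_0\asymp\mathsf M_s^{-1}$ and $\m_3\asymp\mathsf M_s^2$. The third equation now reads $\tilde\m_3'\asymp\mathsf M_s\asymp\tilde\m_3^{1/2}$. Therefore $\mathsf M_s\asymp s$. Since $M$ is nondecreasing, Theorem~\ref{moment} follows. \qed

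\subsection{A Liouville theorem}

Let $g^K_s(x):=K^2g_{Ks}(Kx)$. By Theorem~\ref{moment}, $g_s^K\le Cs^{-2}$ and $\int e^{cx/s}g^K_s\le C/s$. By \eqref{mild}, for $s\le s'$ in a compact subset of $(0,\infty)$ and $x$ outside a vanishing neighborhood of $0$,
\begin{equation}\label{freeze}
g^K_{s'}(x)=g^K_s(x+s'-s)+O(s'-s)+o(1)\qquad\text{as }K\to\infty.
\end{equation}
So along a subsequence the measures $g^K_s(x)\dd x$ converge weakly, for all $s>0$, to measures $a_s$ that depend continuously on $s$. Their moments converge too. We show that
\begin{equation}\label{limit}
a_s(\dd x)=2s^{-2}e^{-2x/s}\dd x .
\end{equation}

Let $m(s)\le C/s$ be the mass of $a_s$. By the previous subsection, $\int x\,a_s(\dd x)=\frac12$. Moreover $\int x^3a_s(\dd x)\asymp s^2$, and this quantity has logarithmic derivative $2m$. Hence
\begin{equation}\label{growth}
\exp\int_t^sm\asymp s/t\qquad\text{for }0<t\le s.
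\end{equation}
For complex $\lambda$ with $\Re\lambda\ge-c/s$, where $c$ is small, set $y(s,\lambda):=\int(e^{-\lambda x}-1)a_s(\dd x)$. Then $|y|\le C\min(|\lambda|,1/s)$. We test the limit of \eqref{mild} against $e^{-\lambda x}-1$. This function vanishes at $0$, so there is no boundary term, and
\[
\partial_sy=\lambda(y+m)+y^2+2my .
\]
Thus $u(s,\lambda):=\exp(-\int_0^sy(t,\lambda)\dd t)$ solves the linear equation
\begin{equation}\label{ode}
\partial_s^2u=(\lambda+2m)\,\partial_su-\lambda mu .
\end{equation}
For each $\lambda$, the function $u$ is defined for $s\le c/|\lambda|$, and \eqref{ode} extends it to all $s>0$. So $u(s,\cdot)$ is an entire function. We fix $s$ and bound it for large $|\lambda|$.

At time $c/|\lambda|$ the pair $(u,\partial_su/\lambda)$ is bounded, and afterwards $m\le C|\lambda|$. Hence $|u|+|\partial_su/\lambda|\le Ce^{C|\lambda|s}$, and $u$ is of exponential type. For $\Re\lambda\ge0$, the bound on $y$ gives $|u|\le C(s|\lambda|)^C$.

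For $\lambda<0$, choose $s_1=C/|\lambda|$ such that $\lambda+2m\le-|\lambda|/2$ on $[s_1,\infty)$. For $t\ge s_1$, \eqref{ode} gives
\[
|\partial_su(t)|\le C|\lambda|e^{-|\lambda|(t-s_1)/2}+\int_{s_1}^t|\lambda|e^{-|\lambda|(t-t')/2}m(t')|u(t')|\dd t'.
\]
Integrating, $|u(t)|\le C+2\int_{s_1}^tm|u|$. So $|u|\le C(s|\lambda|)^2$, by Gr\"onwall's lemma and \eqref{growth}.

The Phragm\'en--Lindel\"of principle in the two left quadrants shows that $u(s,\cdot)$ has polynomial growth. It is therefore a polynomial. For real $\lambda\to+\infty$ we have $-y\le\min(C\lambda,m)$, and \eqref{growth} gives $0<u\le Cs\lambda$. So the degree is at most one. Since $u(s,0)=1$ and $\partial_\lambda u(s,0)=s/2$,
\[
u(s,\lambda)=1+\lambda s/2 .
\]
Inserting this in \eqref{ode} gives $m(s)=1/s$. The Laplace transform of $a_s$ is then $m-\partial_su/u=2s^{-2}/(\lambda+2/s)$. This proves \eqref{limit}, and the convergence holds without taking subsequences.

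\subsection{Pointwise convergence}

We apply \eqref{mild} between $K^{9/10}$ and $K$. The error term is $o(K^{-2})$, and so is the first term, by \eqref{gbounds}. Uniformly in $x\ge(\log K)^3/K$,
\[
g_1^K(x)=\int_{K^{-1/10}}^1(g^K_t*g^K_t)(x+1-t)\,\dd t+o(1).
\]
The integrand is at most $Ct^{-3}e^{-c(x+1-t)/t}$. We may therefore restrict to bounded $x$ and to $t$ bounded away from $0$. On an interval $[s,s+\delta]$, \eqref{freeze} gives
\[
\int_s^{s+\delta}(g^K_t*g^K_t)(x+1-t)\,\dd t=\int_{x+1-s}^{x+1-s+\delta}g^K_s*g^K_s+O(\delta^2)+o(1).
\]
The integral on the right converges uniformly in $x$, since $g_s^K*g_s^K$ converges weakly to a measure without atoms. The same formula holds for the limit \eqref{limit}. Letting $K\to\infty$ and then $\delta\to0$, we find that $g_1^K(x)$ converges uniformly to $\int_0^1(a_t*a_t)(x+1-t)\dd t$. This equals $2e^{-2x}$, because \eqref{limit} solves \eqref{DR}. Proposition~\ref{profile} is proved. \qed

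\section{Proof of Theorem \ref{main} for $\cH_n$}\label{secE}

We need a small negative moment (compare \cite{J21}, for bounded environments):
\begin{equation}\label{neg}
\sup_n\E[W_n^{-\epsilon}]<\infty\qquad\text{for some }\epsilon>0 .
\end{equation}
By \eqref{onestep}, $W_t(\mu)^{1/2}\exp(c\sum_{i\le t}I_i)$ is a supermartingale. By the Paley--Zygmund inequality, $\bbP(W_\infty(\mu)\ge\frac12)\ge c$ for every $\mu$. So there is $A$ such that $\bbP(\sum_iI_i\le A)\ge c/2$ for every $\mu$. By the strong Markov property, $\sum_iI_i$ has an exponential tail. By \eqref{onestep} again, $W_t^{-2\epsilon}\exp(-C\epsilon\sum_{i\le t}I_i)$ is a supermartingale. The Cauchy--Schwarz inequality gives \eqref{neg}.

It suffices to show that $\cH_n(t,f)-\cX_n(t,f)=o(k^{-2/p})$ in $L^1$, for $f\ge0$. To lighten the notation we take $t=1$ and shift time to $(0,n]$. Let $m':=\lfloor n/L^2\rfloor$. The bound \eqref{pigeon} holds for arbitrary integers, so there is $m\in[n/(2L),n/L]$ with $\E[W_m^pD_{m'}(\mu_m)]\le L^{-c}$. By \eqref{neg}, also $\E D_{m'}(\mu_m)\le L^{-c}$. Set $V:=V_{0,m}$ and $Y:=V_{0,n}/V-1$, and write
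\[
\log V_{0,n}=\log V+\big(\log(1+Y)-Y\big)+Y .
\]

\emph{The first term.} Let $V'$ be the part of $V$ coming from paths with $\Delta\le\sqrt mL^{1/4}$. By \eqref{neg}, $\log V(x)$ is within $L^{-c}$ of $\log(V'(x)+1/L)$ in $L^1$. The latter field has variance $O((\log L)^2)$ and range of dependence $O(\sqrt nL^{-1/4})$. So $\langle f_n,\log V-\E\log V\rangle$ is $O(L^{-c})$ in $L^1$.

\emph{The second term.} By \eqref{D2} and Proposition~\ref{apriori}(iii),
\[
\E\Phi(Y(0))\le\E D_n(\mu_m)\le D_n(q_{m'})+L^{-c}\le k^{-2+o(1)}.
\]
We have $|\log(1+Y)-Y|\le C\Phi(Y)+|\log(1+Y)|\ind_{\{Y<-1/2\}}$. By \eqref{neg}, all moments of $\log(1+Y)$ are bounded. H\"older's inequality gives $\E|\log(1+Y)-Y|\le k^{-2+o(1)}=o(k^{-2/p})$.

\emph{The third term.} It is centered, and $\langle f_n,Y\rangle=\langle h,V_{m,n}-1\rangle$ with $h:=(f_n/V)Z_{0,m}$. Note that an $\cF_m$-measurable change $e$ of $h$ costs at most $2\E|e|_1$ in $L^1$. Let $m'':=\lfloor n/\sqrt L\rfloor$.

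By \eqref{neg}, discarding the starting points where $V<L^{-1/8}$ costs $L^{-c}$. By Lemma~\ref{square}(c), what remains of $h$ has mean $p$-th power of $\ell^p$ norm at most $CL^{p/8}M(n)/n$. By Lemma~\ref{square}(d) we can then erase the environment in $(m,m'']$ at cost $L^{-c}$. Restoring the discarded points, we get
\[
\langle f_n,Y\rangle=\langle hP_{m''-m},V_{m'',n}-1\rangle+O(L^{-c})\qquad\text{in }L^1.
\]
By \eqref{neg}, up to an expected mass $L^{-c}$, the probabilities $Z_{0,m}(x,\cdot)/V(x)$ and $P_m(x,\cdot)$ are carried by sites of the same parity within distance $\sqrt mL^{1/8}$ of $x$. This distance is $O(\sqrt{m''}L^{-1/8})$. Hence $\E|hP_{m''-m}-f_nP_{m''}|_1\le L^{-c}$.

Finally, $\langle f_nP_{m''},V_{m'',n}-1\rangle$ is within $L^{-c}$ of $\bW_n(f_n)$ in $L^p$, by Lemma~\ref{square}(d). This concludes the proof of Theorem~\ref{main}. \qed

\end{document}
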